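\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\cU{\mathcal U}
\def\cF{\mathcal F}
\def\eps{\varepsilon}
\def\e{\mathrm e}
\def\d{\,\mathrm d}
\def\s{\mathsf s}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Large deviation principle for one-dimensional\\
attractive particle systems:\\
unknown equilibria and non-convex flux}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider an attractive conservative particle system on $\Z$ with jumps of finite range
and boundedly many particles per site. Under Euler scaling its density converges to the
entropy solution of a scalar conservation law. In general neither the equilibria nor the
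flux are known, and the flux need not be convex or concave.

We prove that the height function of every such system, subject to the usual
irreducibility conditions, satisfies a full large deviation principle on path space. The
rate function integrates a cost over the jumps of a weak solution, and this cost is
constructed by a supermultiplicativity argument based on monotone coupling. For misanthrope
processes with product equilibria we identify the rate function as the functional of
Bellettini, Bertini, Mariani and Novaga, which differs from the Jensen--Varadhan functional
when the flux is neither convex nor concave. In contrast, we exhibit an attractive system
for which neither functional is correct, whatever convex entropy is used.
\end{abstract}

\section{Introduction and main results}

\subsection{Attractive particle systems}

Let $K\geq1$ be an integer and let $(\eta_t)_{t\geq0}$ be the Markov process on
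$\{0,\dots,K\}^\Z$ with generator
\begin{equation}
(Lg)(\eta)=\sum_{i,j\in\Z}p(j-i)\,c(\eta(i),\eta(j))\,[g(\eta^{ij})-g(\eta)],
\end{equation}
where $\eta^{ij}$ results from moving one particle from $i$ to $j$. Throughout the paper,
$p$ is a probability on $\Z\setminus\{0\}$ with finite support, and
\begin{align}
&\textstyle\sum_{n\geq1}[p^{*n}(z)+p^{*n}(-z)]>0\quad\text{for all }z\neq0,\label{irr}\\
&c(0,\cdot)=c(\cdot,K)=0,\qquad c(1,K-1)>0,\\
&c(n,m)\text{ is non-decreasing in $n$ and non-increasing in $m$.}\label{attr}
\end{align}
Examples are the misanthrope processes \cite{Co} with bounded occupation and the
$K$-exclusion process \cite{Se99}, which has $c(n,m)=1_{\{n>0,\,m<K\}}$.

The \emph{height function} $h_t\colon\Z\to\Z$ satisfies $h_t(i-1)-h_t(i)=\eta_t(i)$, and
$h_t(i)-h_0(i)$ is the net number of particles that have crossed the bond $(i,i+1)$ to the
right. We interpolate it linearly and put
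\begin{equation}
\phi_N(t,x)=N^{-1}h_{Nt}(Nx),
\end{equation}
where $N\to\infty$ through the reals. Then $\phi_N(t)$ lies in
\[
\cU=\{u\colon\R\to\R:\ 0\leq u(x)-u(y)\leq K(y-x)\text{ for }x\leq y\},
\]
which carries the topology of locally uniform convergence.

Bahadoran, Guiol, Ravishankar and Saada \cite{BGRS} proved that there is a Lipschitz
function $f\colon[0,K]\to\R$, the \emph{flux}, with the following property. If
$N^{-1}\sum_i\eta_0(i)\delta_{i/N}$ converges vaguely to $\rho_0(x)\d x$, then the same
measure at time $Nt$ converges in probability to $\rho(t,x)\d x$, where $\rho$ is the
Kruzhkov entropy solution of
\begin{equation}\label{cl}
\partial_t\rho+\partial_xf(\rho)=0,\qquad\rho(0)=\rho_0.
\end{equation}
In general there is no formula for $f$. We allow it to have inflections, corners and affine
pieces.

By a \emph{weak solution} we mean a Lipschitz function $\phi$ with $\phi(t)\in\cU$ and
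$\partial_t\phi=f(\rho)$ a.e., where $\rho=-\partial_x\phi$ is its \emph{density}. We write
$S_tu$ for the weak solution that starts from $u\in\cU$ and whose density is the entropy
solution. We fix a constant $A\geq1$ that exceeds the supremum norm and the Lipschitz
constant of $f$, and is large enough for Lemma~\ref{comp} below.

\subsection{The cost of a jump}

Given $|v|\leq A$ and $r\in\R$, put
\begin{equation}
F(k)=f(k)-vk-r,
\end{equation}
and let $Z_-,Z_+$ be connected components of $\{F=0\}$. A \emph{front} of \emph{type}
$(v,r,Z_-,Z_+)$ is a function
\[
V(t,x)=rt+w(x-vt),\qquad w\in\cU,\quad w(0)=0,
\]
such that $-w'\in Z_-$ a.e.\ on $(-\infty,0)$ and $-w'\in Z_+$ a.e.\ on $(0,\infty)$. Fronts
are weak solutions. The basic example is the \emph{jump} $V_{a,b}$, with density $a$ on the
left and $b\neq a$ on the right. Its $v$ and $r$ are determined by $F(a)=F(b)=0$. If $f$ has
no affine pieces, then every front with $Z_-\neq Z_+$ is a jump.

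Start the system from $h_0(i)=\lfloor NV(0,i/N)\rfloor$ and define
\begin{equation}
E_N(V,\eps,M)=\big\{|\phi_N(1)-V(1)|\leq\eps\text{ on }[-M,M]\big\}.
\end{equation}

\begin{theorem}\label{T1}{\bf[Jump cost]}\\
(a) For every front $V$ there is a $\sigma(V)\in[0,\infty]$, depending only on the type of
$V$, such that
\[
\sigma(V)=\sup_{\eps,M}\,\liminf_{N\to\infty}\,-\tfrac1N\log\P(E_N(V,\eps,M))
=\sup_{\eps,M}\,\limsup_{N\to\infty}\,-\tfrac1N\log\P(E_N(V,\eps,M)).
\]
(b) The cost $\sigma(a,b)=\sigma(V_{a,b})$ is zero if and only if Oleinik's condition holds,
i.e., $\sgn(a-b)F\leq0$ between $a$ and $b$.\\
(c) If $a',b'$ are zeros of the function $F$ of $V_{a,b}$, and $a\geq a'>b'\geq b$ or
$a\leq a'<b'\leq b$, then $\sigma(a',b')\leq\sigma(a,b)$.
\end{theorem}

\subsection{Large deviation principle}

Fix $T>0$, and let $\phi$ be a Lipschitz function on $[0,T]\times\R$ with $\phi(t)\in\cU$.
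The \emph{box} of size $\delta$ at $z=(t,x)$ is
$B(z,\delta)=[t,t+\delta]\times[x-A\delta,x+A\delta]$. We call it \emph{$\eps$-bad} if
\begin{equation}
|\phi(t+\delta,x)-S_\delta[\phi(t)](x)|>\eps\delta.
\end{equation}
For $O\subset\R^2$, let $\Pi_\eps(O)$ be the supremum of the total size of finitely many
$\eps$-bad boxes that lie in $O$ and have disjoint interiors. We call $\phi$ \emph{tame} if
$\Pi_\eps(\R^2)<\infty$ for every $\eps>0$.

A \emph{curve} is an $A$-Lipschitz map $\gamma\colon[0,T]\to\R$, identified with its graph. A
\emph{blow-up} of $\phi$ at $z$ is a locally uniform limit point, as $\delta\downarrow0$, of
\[
\phi^{z,\delta}=\delta^{-1}[\phi(z+\delta\,\cdot)-\phi(z)].
\]
Let $\phi$ be tame and let $\gamma$ be a curve. Proposition~\ref{trace} shows that, for a.e.\
$t$, some blow-up at $(t,\gamma(t))$ is a front with speed $\gamma'(t)$, and that all such
fronts have the same type. Write $\sigma_\phi(t,\gamma(t))$ for their cost. For $g\geq0$ put
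\begin{equation}
\Lambda(g)=\sup_\Gamma\int_0^T\sum_{x\in\Gamma(t)}g(t,x)\d t,
\end{equation}
where $\Gamma$ runs over finite unions of curves and $\Gamma(t)=\{x:(t,x)\in\Gamma\}$. Given
$u\in\cU$, define
\begin{equation}
I(\phi)=\begin{cases}\Lambda(\sigma_\phi)&\text{if $\phi$ is tame and $\phi(0)=u$},\\
\infty&\text{otherwise.}\end{cases}
\end{equation}

\begin{theorem}\label{T2}{\bf[LDP]} Let the initial heights be deterministic, with
$\phi_N(0)\to u$.\\
(a) The family $(\phi_N)$ satisfies the large deviation principle (LDP) on $D([0,T],\cU)$
with speed $N$ and good rate function $I$.\\
(b) If $I(\phi)<\infty$, then $\phi$ is a weak solution. The only zero of $I$ is
$t\mapsto S_tu$.\\
(c) If $\phi$ is a weak solution with $\phi(0)=u$ whose density has finite total variation on
$(0,T)\times\R$, then
\[
I(\phi)=\int_0^T\sum_{x:\ \rho(t,x-)\neq\rho(t,x+)}\sigma\big(\rho(t,x-),\rho(t,x+)\big)\d t.
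\]
\end{theorem}

\noindent
Theorems~\ref{T1} and \ref{T2} are the subject of Sections~\ref{S2} and \ref{S3}. By
contraction they yield an LDP for the current across any bond.

\subsection{Entropy formulas}

Can $I$ be expressed through entropy production? Suppose first that $\sum_zzp(z)\neq0$ and
that there are weights $\omega(n)>0$, with $\omega(0)=1$, such that
\begin{equation}\label{prod}
\begin{aligned}
c(n,m)-c(m,n)&=c(n,0)-c(m,0),&&0\leq n,m\leq K,\\
\omega(n)\omega(m)c(n,m)&=\omega(n-1)\omega(m+1)c(m+1,n-1),&&n>0,\ m<K.
\end{aligned}
\end{equation}
Then the product measures with marginals proportional to $\omega(n)\e^{\theta n}$ are
equilibria \cite{Co}, and $f(\rho)$ is the mean current in the one with density $\rho$. In
particular, $f$ is analytic on $[0,K]$ and not affine. Define the entropy and the Kruzhkov
productions of a weak solution by
\[
\s(\rho)=\sup_\theta\Big[\theta\rho-\log\sum_n\omega(n)\e^{\theta n}\Big],\qquad
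\mu_k=\tfrac12\partial_t|\rho-k|+\tfrac12\partial_x\big[\sgn(\rho-k)(f(\rho)-f(k))\big].
\]
For open $O$, let
$\mu_k^+(O)=\sup\{\langle\mu_k,\chi\rangle:\chi\in C_c^\infty(O),\,0\leq\chi\leq1\}$ and
\begin{equation}\label{H}
H(\phi,O)=\int_0^K\s''(k)\,\mu_k^+(O)\d k.
\end{equation}

\begin{theorem}\label{T3}{\bf[Product equilibria]} Assume \eqref{prod} and
$\sum_zzp(z)\neq0$.\\
(a) For all $a\neq b$,
\begin{equation}\label{formula}
\sigma(a,b)=\int_{a\wedge b}^{a\vee b}\big[\sgn(a-b)F(k)\big]^+\,\s''(k)\d k.
\end{equation}
(b) $I(\phi)=H(\phi,(0,T)\times\R)$ for every weak solution $\phi$ with $\phi(0)=u$.
\end{theorem}

The Jensen--Varadhan functional takes the positive part after the integration over $k$. For
convex or concave $f$ this gives every jump the same cost as \eqref{formula}. The point of
Theorem~\ref{T3} is the remaining case: there are then jumps across which $F$ changes sign,
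and the Jensen--Varadhan functional strictly underestimates their cost.

Both functionals assign the cost $\int_b^aF\,\s''\d k$ to a jump with $a>b$ and $F\geq0$ on
$[b,a]$. Without \eqref{prod}, even this can fail for every choice of convex entropy.

\begin{theorem}\label{T4}{\bf[No entropy formula]} Let $K=2$, $p(1)=1$,
$c(1,0)=c(2,0)=c(2,1)=1$ and $c(1,1)=\beta$. For $\beta>0$ small enough, there is no
non-negative measure $m$ on $(0,2)$ such that $\sigma(a,b)=\int_{(b,a)}F\d m$ for all $a>b$
with $F\geq0$ on $[b,a]$.
\end{theorem}

\noindent
Sections~\ref{S4} and \ref{S5} contain the proofs of Theorems~\ref{T3} and \ref{T4}.

\subsection{Discussion}

{\bf Literature.}
For the totally asymmetric simple exclusion process (TASEP), Jensen \cite{Je} and Varadhan
\cite{Va} proved the upper bound with their functional, and the lower bound for special weak
solutions; see also Vilensky \cite{Vi}. Quastel and Tsai \cite{QT} obtained the full LDP for
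TASEP from a determinantal formula. Theirs is the closest earlier result. One-point large
deviations are known for TASEP \cite{Se98} and for its partially asymmetric version
\cite{DZ}, and there is a process-level LDP for the directed landscape \cite{DDV}. In all
these models the flux is quadratic and the equilibria are explicit.

The functional \eqref{H} was introduced by Bellettini, Bertini, Mariani and Novaga
\cite{BBMN} and by Mariani \cite{Ma} for viscous and stochastic approximations of \eqref{cl}.
They proved one bound in general and the other for a class of special solutions, and observed
that it differs from the Jensen--Varadhan functional for non-convex flux. Barr\'e and
Feliachi \cite{BF} asked how general the Jensen--Varadhan functional is, and argued on a
different model that it is not universal. We know of no earlier proof of the path-space LDP
for a system \eqref{irr}--\eqref{attr} with unknown equilibria, or with a flux that is neither
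convex nor concave.

\medskip\noindent
{\bf Method.}
Our starting point is the argument of Avena, den Hollander and Redig \cite{AdHR} for a random
walk driven by an attractive spin-flip system. They obtain a rate function without a formula:
monotone coupling lets the system be restarted after a one-sided event, and the probabilities
then multiply. Proposition~\ref{super} applies this idea to the event that the height stays
below a front. Disjoint time intervals are independent here, so the FKG inequality used in
\cite{AdHR} is not needed. Three further steps are: confining the event to a strip, making the
bound two-sided by feedback, and reducing a general path to finitely many curves.

Lemma~\ref{comp} is a superexponential form of the macroscopic stability of Bramson and
Mountford \cite{BM}, and its first step follows Liggett's ordering argument
\cite[Section VIII.3]{Li}. Blow-up analysis of non-entropic solutions goes back to De Lellis,
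Otto and Westdickenberg \cite{DOW}, and local comparison with the entropy solution is used by
Lamy and Otto \cite{LO}. Marconi \cite{Mar} proved that finite entropy production for
Burgers' equation is concentrated on curves. Iterating blow-ups is an idea of Preiss
\cite{Pr}. Time reversal, which we use in Section~\ref{S4}, is a classical route to the
Jensen--Varadhan cost.

\medskip\noindent
{\bf What remains open.}
We do not compute $\sigma$ for $K$-exclusion, and without \eqref{prod} we do not show that
$\sigma$ is always finite.

\section{Proof of Theorem~\ref{T1}}\label{S2}

Section~\ref{S21} collects three lemmas on comparison and concentration. Section~\ref{S22}
confines the event $E_N$ to a strip, and Section~\ref{S23} iterates it.

\subsection{Three lemmas}\label{S21}

We use the graphical construction. Arrows from $i$ to $j$ appear at rate $p(j-i)c(K,0)$ and
carry independent uniform marks in $[0,c(K,0)]$. An arrow moves a particle if its mark is
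below $c(\eta(i),\eta(j))$.

Let $\Phi_{s,t}u(x)=N^{-1}h_{Nt}(Nx)$ for the system started at time $Ns$ from the heights
$\lfloor Nu(i/N)\rfloor$. For a rectangle $Q$, define $\Phi^Q_{s,t}$ in the same way, using
only the arrows with both ends in $NQ$. Let $\hat\Phi_{s,t}u(x)=\Phi^Q_{s,t}u(x)$ with
$Q=B((s,x),t-s)$.

A family of events is \emph{negligible} if $N^{-1}\log\P\to-\infty$. It remains so after
conditioning on events of probability at least $\e^{-CN}$. A difference of two elements of
$\cU$ is $K$-Lipschitz, so estimates at single points extend to bounded intervals by means of
a finite grid. Rounding to the lattice causes errors $O(1/N)$, which we absorb in the
tolerances.

\begin{lemma}\label{comp}
If $A$ is large enough, then for all $\delta,\eps>0$ the following events are negligible,
uniformly in $u,u',x,\alpha$ and in the possibly unbounded rectangles
$Q,Q'\supset B((0,x),\delta)$:\\
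(a) $\Phi^Q_{0,\delta}u(x)>\Phi^{Q'}_{0,\delta}u'(x)+\alpha+\eps$, provided
$u\leq u'+\alpha$ on $[x-A\delta,x+A\delta]$;\\
(b) $|\Phi_{0,t}u(x)-\Phi_{0,s}u(x)|>A|t-s|+\eps$ for some $s,t\leq\delta$.
\end{lemma}

In particular, $\Phi$ and $\hat\Phi$ can be interchanged.

\begin{proof}
Take $x=0$ and $\eps<1$. Write $o(N^2)$ for a quantity that, for each $\eps'>0$, exceeds
$\eps'N^2$ only on a negligible event. The exponential martingale inequality gives the
following fact. A sum of bounded jumps, triggered by the arrows at $O(N)$ sites during a time
$O(N)$, differs from its compensator by $o(N^2)$, uniformly in time.

For (b), note that the sum of the heights over $\eps N/(4K)$ consecutive sites changes by at
most the total length of the arrows meeting these sites. Apply the fact to this length, with
$A>c(K,0)\sum_z|z|p(z)$.

For (a), let $\eta,\eta'$ be the two configurations. Site $i$ holds $|\eta(i)-\eta'(i)|$
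\emph{discrepancies}, whose sign is that of $\eta(i)-\eta'(i)$. By \eqref{attr}, a shared
arrow that acts in only one system either moves a discrepancy or annihilates two of opposite
sign.

\medskip\noindent{\bf 1. Opposite discrepancies are rarely close.}
A \emph{pattern} is a value of $(\eta,\eta')$ on an interval of fixed length. Call it
\emph{rare} if the number of its occurrences in $|i|\leq(A-\frac12)\delta N$, integrated over
$[0,\delta N]$, is $o(N^2)$. The number of annihilations in this window is at most $O(N)$ plus
the number of arrows over its endpoints, hence $o(N^2)$. So a pattern is rare if one arrow can
produce an annihilation in it.

Next, a pattern is rare if one arrow can turn it into a rare pattern $\pi$. Indeed, $\pi$ is
destroyed only $o(N^2)$ times, and it is created at most $O(N)$ times more often than it is
destroyed.

Suppose that two sites carry opposite discrepancies. By \eqref{irr}, a self-avoiding path of
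$p$-steps leads from one of them to the other. Apply arrows along this path, with marks below
$c(1,K-1)$, until neither configuration can change. Along the path both configurations then
have the form $(0,\dots,0,n,K,\dots,K)$. They are thus ordered, so an annihilation has taken
place. Hence, if $X_\tau$ counts the pairs of opposite discrepancies within the range of $p$
from each other in $|i|\leq(A-\frac34)\delta N$, then $\int_0^{\delta N}X_\tau\d\tau=o(N^2)$.

\medskip\noindent{\bf 2. A weighted count.}
Let $D=h-h'-\lceil\alpha N\rceil$. Give the discrepancies at $i$ the distinct integer
\emph{levels} in $(D(i-1)\wedge D(i),\,D(i-1)\vee D(i)]$, and give level $l$ the weight
$l^+\wedge N$. Let $\vartheta$ be smooth and non-decreasing, and vanish exactly on
$(-\infty,0]$. Put
\[
\chi(\tau,i)=\vartheta\big((A-1)\delta-(A-2)\tau/N-|i|/N\big).
\]
Let $W_\tau$ be the sum over all discrepancies of weight times $\chi$. Then $W_0=0$.

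An arrow affects only the discrepancies in the closed interval between its ends. If these have
one sign, then their set of levels does not change, and each level moves a bounded distance.
The resulting increase of $W$ is at most the sum over these discrepancies of weight times
$C_0\vartheta'/N+O(N^{-2})$, with $C_0$ depending only on $p$. If both signs occur, then $W$
increases by $O(1)$, because the number of discrepancies does not grow and all the levels
involved differ by $O(1)$.

For $A$ large, the time derivative of $\chi$ cancels the terms with $\vartheta'$ in the
compensator of the upward jumps. What remains is $O(1+X_\tau)$ per unit of time. By Step 1,
$\sup_\tau W_\tau=o(N^2)$.

\medskip\noindent{\bf 3. Conclusion.}
On $|i|\leq\delta N/2$ the function $\chi$ is bounded away from $0$. So at all times only
$o(N)$ discrepancies there have level above $\eps N/3$. The sum
$\sum_{|i|\leq\delta N/4}(D(i)-\eps N/2)^+$ starts from $0$, has bounded jumps, and can increase
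only through arrows at these discrepancies. It therefore stays $o(N^2)$. On the event in (a)
it ends at a value of order at least $N^2$.
\end{proof}

\begin{lemma}\label{chain}
Let $\eps>0$ and define $\theta$ by $\e^{\theta\eps}=4(6A+1)$. Suppose that
\[
D_i(j)\leq\max_{|j'-j|\leq3A}D_{i-1}(j')+Y_{i,j},\qquad1\leq i\leq n,\ j\in\Z,
\]
where $Y_{i,j}$ is adapted to a filtration $(\cF_i)$ and
$\E[\e^{\theta Y_{i,j}}\mid\cF_{i-1}]\leq2\e^{\theta\eps}$. Then
$\P(D_n(j)>\sup D_0+2\eps n)\leq2^{-n}$ for all $j$.
\end{lemma}

\begin{proof}
At most $(6A+1)^n$ paths lead back from $(n,j)$. Along each of them the sum of the $Y$'s
exceeds $2\eps n$ with probability at most $(2\e^{-\theta\eps})^n$.
\end{proof}

By Cauchy--Schwarz, the moment condition holds once the conditional mean of
$\e^{2\theta Y_{i,j}}$ is bounded and the conditional probability of $\{Y_{i,j}>\eps\}$ is
small enough.

\begin{lemma}\label{conc}
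(a) If $u\leq u'+\alpha$ on $[x-At,x+At]$, then $S_tu(x)\leq S_tu'(x)+\alpha$.\\
(b) For every $\eps>0$ there is a $\kappa(\eps)>0$ such that, for every $\delta>0$ and all
large $N$,
\[
\sup_{u,x}\P\big(|\Phi_{0,\delta}u(x)-S_\delta u(x)|>\eps\delta\big)
\leq\e^{-\kappa(\eps)\delta N}.
\]
The same holds for $\hat\Phi$.
\end{lemma}

\begin{proof}
To compute the height at $(t,x)$ we may remove all particles outside a bounded interval, by
Lemma~\ref{comp}(a) and the finite speed of propagation in \eqref{cl}. Up to a constant, the
height is then the mass to the right of $x$. So the hydrodynamic limit gives
$\Phi_{0,t}u(x)\to S_tu(x)$ in probability along integer $N$. Together with
Lemma~\ref{comp}(a) this proves (a). The convergence is uniform in $u$, because $\cU$ is
compact modulo constants.

For (b), fix a large integer $\ell$ and put $u_i=\ell^{-1}h_{i\ell}(\ell\,\cdot)$. Let $D_i(j)$
and $Y_{i,j}$ be the suprema over $[j,j+1]$ of $|u_i-S_iu_0|$ and $|u_i-S_1u_{i-1}|$. The
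recursion of Lemma~\ref{chain} holds by (a). The conditional probability of
$\{Y_{i,j}>\eps/3\}$ tends to zero as $\ell\to\infty$, uniformly in the past. Moreover,
\begin{equation}\label{Poi}
Y_{i,j}\leq C+\xi/\ell,
\end{equation}
where $\xi$, the number of arrows over one bond during the step, is Poisson with mean
$O(\ell)$. Apply Lemma~\ref{chain} with $\eps/3$ and $n=\lfloor\delta N/\ell\rfloor$, and use
Lemma~\ref{comp}(b) for the remaining time.
\end{proof}

We also record that if the density of $w\in\cU$ stays in one component of $\{F=0\}$, then
\begin{equation}\label{flat}
S_tw(x)=rt+w(x-vt),
\end{equation}
because $f$ is affine on that component.

\subsection{Confinement to a strip}\label{S22}

Let $E_N^\leq(V,\eps,M)=\{\phi_N(1)\leq V(1)+\eps\text{ on }[-M,M]\}$. Conditioning on $E_N$ or
$E_N^\leq$ might disturb the system near $\pm M$. The next lemma removes this effect.

\begin{lemma}\label{strip}
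For all $\eps>0$ and $\lambda<\infty$ there is an $M=M(\eps,\lambda)\geq A$ with the following
property. Let $V$ be a front with $\P(E_N(V,\eps,M))\geq\e^{-\lambda N}$ for an unbounded set of
$N$. For large $N$ in this set there is an event $G_N$, determined by the arrows in
$N([0,1]\times[-M,M])$, such that $\P(G_N)\geq\P(E_N(V,\eps,M))/M$ and
\[
\sup_{x\in\R}\P\big(|\hat\Phi_{0,1}V(0)(x)-V(1,x)|>5\eps\,\big|\,G_N\big)\to0.
\]
The same holds for $E_N^\leq$, with the absolute value removed.
\end{lemma}

\begin{proof}
Say that $x\in(\eps/K)\Z$ \emph{fails} if $|\hat\Phi_{0,1}V(0)(x)-V(1,x)|>2\eps$. In the
one-sided case, omit the absolute value. For $|x|\geq2A$ we have $V(1,x)=S_1V(0)(x)$ by
\eqref{flat}, so $x$ fails with probability at most $\e^{-\kappa N}$, where
$\kappa=\kappa(\eps)$.

Choose an integer $n$ with $n\kappa/2>\lambda$, and put $m_j=10Aj$ and $M=m_n$. For
$1\leq j\leq n$, let $\cF_j$ be generated by the arrows in $N([0,1]\times[-m_j,m_j])$. Let $L_j$
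be the event that some point within distance $A$ of $\pm m_j$ fails, and put
\[
B_j=\{\P(L_j\mid\cF_j)>\e^{-\kappa N/2}\},\qquad
G^j=B_j^c\cap\{\text{no $x$ with $|x|\leq m_j-A$ fails}\}\in\cF_j.
\]
The event $B_j$ depends only on arrows within distance $2A$ of $\pm m_j$, so the $B_j$ are
independent. By Markov's inequality,
$\P(\bigcap_jB_j)\leq C\e^{-n\kappa N/2}=o(\P(E_N))$. Up to a negligible event, $E_N$ is
contained in the union of $\bigcap_jB_j$ and the $G^j$. Hence $\P(G^j)\geq\P(E_N)/(2n)$ for
some $j$, and we take $G_N=G^j$.

Given $G^j$, points with $|x|\leq m_j-A$ do not fail. Points within distance $A$ of $\pm m_j$
fail with probability at most $\e^{-\kappa N/2}$. The failure of any other point is independent
of $G^j$. Lemma~\ref{comp}(a) and the Lipschitz bound extend the estimate to all $x$.
\end{proof}

\subsection{Supermultiplicativity}\label{S23}

Put
\[
\underline\sigma(V)=\sup_{\eps,M}\liminf_{N\to\infty}-\tfrac1N\log\P(E_N^\leq(V,\eps,M)),\qquad
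\overline\sigma(V)=\sup_{\eps,M}\limsup_{N\to\infty}-\tfrac1N\log\P(E_N(V,\eps,M)).
\]
We order the components of $\{F=0\}$ from left to right.

\begin{proposition}\label{super}
Let $V,\tilde V$ be fronts of types $(v,r,Z_-,Z_+)$ and $(v,r,\tilde Z_-,\tilde Z_+)$, with
$Z_-\geq\tilde Z_->\tilde Z_+\geq Z_+$. Then
$\overline\sigma(\tilde V)\leq\underline\sigma(V)$.
\end{proposition}

\begin{proof}
Fix $\lambda>\underline\sigma(V)$ and $\eps>0$, and let $M=M(\eps,\lambda)$. For arbitrarily
large $\ell$, the one-sided version of Lemma~\ref{strip} gives an event $G_\ell$ with
$\P(G_\ell)\geq\e^{-\lambda\ell}/M$. We use it repeatedly at a scale $N\gg\ell$.

Start the system from $\tilde V(0)$ at scale $N$. Measure it in units of $\ell$ and in the frame
of the front:
\[
u_i(y)=\ell^{-1}h_{i\ell}(\ell(y+vi))-ri,\qquad
\tilde w(y)=(N/\ell)\,\tilde V(0,\ell y/N).
\]
Our aim is to keep $u_i$ near $\tilde w$ for $i\leq n=\lfloor N/\ell\rfloor$.

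\medskip\noindent{\bf 1. Feedback.}
Define a law $\mathbb Q$ step by step. If $u_i(0)>0$, then the arrows during
$[i\ell,(i+1)\ell]$ are conditioned on the translate of $G_\ell$ by $(i\ell,vi\ell)$. Otherwise
they are not conditioned. Then
\begin{equation}\label{dens}
\mathrm d\mathbb Q/\mathrm d\P\leq(M\e^{\lambda\ell})^n.
\end{equation}

\medskip\noindent{\bf 2. Barriers.}
Write $\bar Sg(y)=S_1g(y+v)-r$ for one step in the moving frame. Extend each half of $\tilde w$
to $\R$, keeping its density in the same component. Since $\tilde Z_->\tilde Z_+$, the function
$\tilde w$ is the maximum of the two extensions. By \eqref{flat} and Lemma~\ref{conc}(a),
\begin{equation}\label{lowbar}
\bar S\tilde w\geq\tilde w\quad\text{on }\R.
\end{equation}

Let $M'=M+5A$. Let $W\in\cU$ equal $V(0)$ on $[-M',M']$ and have the derivative of $\tilde w$
elsewhere, so that $|W-\tilde w|\leq KM'$. On a half-line where the components of $V$ and
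$\tilde V$ agree, the density of $W$ stays in that component. On a half-line where they differ,
$V(0)-\tilde w$ increases with $|y|$, so $W$ is the minimum of $V(0)$ and
$\tilde w+\text{const}$. In both cases,
\begin{equation}\label{upbar}
\bar SW(y)\leq W(y)\quad\text{for }|y|\geq3A.
\end{equation}

\medskip\noindent{\bf 3. One step.}
Put $B=3KM'+|r|+A+1$ and $\Delta_i=\max\{B,\,u_i-W,\,\tilde w-u_i\}$, so that $\Delta_0=B$. We
claim that
\begin{equation}\label{onestep}
\Delta_{i+1}(y)\leq\max_{|y'-y|\leq2A}\Delta_i(y')+6\eps
\end{equation}
with conditional $\mathbb Q$-probability tending to $1$ as $\ell\to\infty$, uniformly in $y$,
$i$, $N$ and the past. There are three cases.
\begin{itemize}
\item $|y|>M+3A$. The box that determines $u_{i+1}(y)$ contains no conditioned arrows. The claim
follows from Lemma~\ref{conc}, \eqref{lowbar} and \eqref{upbar}.
\item $|y|\leq M+3A$ and $u_i(0)>0$. On the base of that box $W=V(0)$, so Lemmas~\ref{comp}(a)
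and \ref{strip} give the bound on $u_{i+1}-W$. Since $u_i(0)>0$, Lemma~\ref{comp}(b) gives
$(\tilde w-u_{i+1})(y)\leq B$.
\item $|y|\leq M+3A$ and $u_i(0)\leq0$. Nothing is conditioned, so Lemma~\ref{conc} and
\eqref{lowbar} give the bound on $\tilde w-u_{i+1}$. Since $u_i(0)\leq0$, Lemma~\ref{comp}(b)
gives $(u_{i+1}-W)(y)\leq B$.
\end{itemize}

\medskip\noindent{\bf 4. Many steps.}
Let $D_i(j)=\sup_{[j,j+1]}\Delta_i$, and let $Y_{i,j}\geq0$ be minimal such that the recursion
in Lemma~\ref{chain} holds. By \eqref{onestep}, $Y_{i,j}\leq7\eps$ with conditional probability
tending to $1$. The bound \eqref{Poi} holds again, and Jensen's inequality shows that
\[
\E[\e^{2\theta\xi/\ell}\mid G_\ell]\leq\big(\E[\e^{2\theta\xi}]/\P(G_\ell)\big)^{1/\ell}
\]
is bounded in $\ell$. So Lemma~\ref{chain} applies under $\mathbb Q$ for large $\ell$.

Fix such an $\ell$ and any $R$. With $\mathbb Q$-probability tending to $1$ as $N\to\infty$, we
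have $|u_n-\tilde w|\leq2B+14\eps n$ on $[-Rn,Rn]$. By \eqref{dens}, and Lemma~\ref{comp}(b) for
the remaining time,
\[
\limsup_{N\to\infty}-\tfrac1N\log\P(E_N(\tilde V,15\eps,R'))\leq\lambda+\ell^{-1}\log M
\qquad\text{for every }R'.
\]
Let $\ell\to\infty$, then $\eps\downarrow0$ and $\lambda\downarrow\underline\sigma(V)$.
\end{proof}

We can now complete the proof of Theorem~\ref{T1}. Both quantities in (a) lie between
$\underline\sigma(V)$ and $\overline\sigma(V)$. So Proposition~\ref{super} gives (a) and (c)
when $Z_->Z_+$. The case $Z_-<Z_+$ is the same, with all inequalities between heights reversed.
If $Z_-=Z_+$, then $\sigma(V)=0$ by \eqref{flat} and Lemma~\ref{conc}(b). Finally, Oleinik's
condition holds if and only if $V_{a,b}$ is the entropy solution. By scaling this is equivalent
to $S_1V_{a,b}(0)=V_{a,b}(1)$, and so (b) follows from Lemma~\ref{conc}(b).

\section{Proof of Theorem~\ref{T2}}\label{S3}

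Sections~\ref{S31} and \ref{S32} are deterministic and describe tame paths. The upper and lower
bounds are derived in Sections~\ref{S33} and \ref{S34}.

\subsection{Fronts along curves}\label{S31}

Let $\phi$ be tame. If $\partial_t\phi\neq f(\rho)$ on a set of positive area, then for some
$\eps$ and all small $\delta$ there are of the order of $\delta^{-2}$ disjoint $\eps$-bad boxes of
size $\delta$. This is impossible, so $\phi$ is a weak solution. In particular, it is
$A$-Lipschitz in $t$.

Write $\Gamma^\zeta$ for the $\zeta$-neighborhood of a compact set $\Gamma$. We have
\begin{equation}\label{thin}
\lim_{\zeta\downarrow0}\Pi_\eps(\Gamma^\zeta\setminus\Gamma)=0.
\end{equation}
Indeed, finitely many boxes that avoid $\Gamma$ also avoid a neighborhood of it. A positive
limit would therefore give infinitely many disjoint families whose total sizes are bounded away
from zero.

\begin{proposition}\label{trace}
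Let $\gamma_1,\dots,\gamma_q$ be curves. There is a sequence $\delta_n\downarrow0$ such that, for
a.e.\ $t$, every $j$ and $z=(t,\gamma_j(t))$:\\
(a) every limit point of $(\phi^{z,\delta_n})$ is a front with speed $\gamma_j'(t)$;\\
(b) all blow-ups at $z$ that are fronts with this speed have the same type.
\end{proposition}

\begin{proof}
{\bf 1. Away from the curve.}
Fix $\gamma=\gamma_j$. For a.e.\ $t$ the following holds for all $\eps$ and $C$:
\begin{equation}\label{nobad}
\begin{gathered}
\text{for small $\delta$, no $\eps$-bad box of size $\delta$ that avoids $\gamma$}\\
\text{lies in the ball of radius $C\delta$ around $(t,\gamma(t))$.}
\end{gathered}
\end{equation}
To see this, fix $\eps$ and $C$, and cover the exceptional times by the corresponding intervals
$[t-C\delta,t+C\delta]$ with $C\delta<\zeta$. By the $5r$-covering lemma, their outer measure is
at most $10C\,\Pi_\eps(\gamma^\zeta\setminus\gamma)$, which tends to zero by \eqref{thin}.

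Consider the compact metric space of pairs $(v,\psi)$, where $|v|\leq A$ and
$\psi\colon\R^2\to\R$ is $A$-Lipschitz in $t$, with $\psi(t)\in\cU$ and $\psi(0,0)=0$. (Extend
$\phi$ to be constant in time outside $[0,T]$.) Let $\mathcal G$ be the closed set of pairs for
which $\psi$ is linear on the line $x=vt$, and no box avoiding this line is $\eps$-bad for any
$\eps$. By \eqref{nobad} and the a.e.\ differentiability of $\gamma$ and of
$t\mapsto\phi(t,\gamma(t))$, for a.e.\ $t$ every blow-up $\psi$ satisfies
$(\gamma'(t),\psi)\in\mathcal G$.

The pairs $(v,V)$ with $V$ a front of speed $v$ also form a closed set. Let $d(v,\psi)$ denote
the distance to this set.

\medskip\noindent{\bf 2. Traces.}
We claim that every $(v,\psi)\in\mathcal G$ satisfies
\begin{equation}\label{second}
\lim_{\lambda\downarrow0}\int_0^1d\big(v,\psi^{(\tau,v\tau),\lambda}\big)\d\tau=0.
\end{equation}
Let $\psi(\tau,v\tau)=r\tau$ and $y=x-v\tau$. On $y>0$ the density $\rho(\tau,y)$ of $\psi$ is an
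entropy solution of $\partial_\tau\rho+\partial_yF(\rho)=0$. We use Panov's trace theorem
\cite{Pa}: \emph{for a bounded entropy solution on a half-plane with continuous flux, and for
every $k$, the normal flux $\sgn(\rho-k)(F(\rho)-F(k))$ has an essential limit in
$L^1_{\rm loc}(\mathrm d\tau)$ as $y\downarrow0$.} No non-degeneracy of the flux is required.

Taking $k=0$, we see that $F(\rho)$ has a strong limit. This limit is $0$, because
$F(\rho(\cdot,y))$ is the $\tau$-derivative of $\psi(\tau,v\tau+y)-r\tau=O(y)$. Let $\mathcal K$
be a countable dense subset of $\{F\neq0\}$. It follows that $\sgn(\rho-k)$ has a strong limit
$s_k(\tau)\in\{\pm1\}$ for every $k\in\mathcal K$.

Every sequence $\lambda\downarrow0$ therefore has a subsequence along which, for a.e.\ $\tau$, the
functions $\rho_\lambda=\rho(\tau+\lambda\,\cdot,\lambda\,\cdot)$ satisfy $F(\rho_\lambda)\to0$ and
$\sgn(\rho_\lambda-k)\to s_k(\tau)$ in $L^1_{\rm loc}$, for all $k\in\mathcal K$. Hence
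$\rho_\lambda$ approaches, in measure, the interval
\[
Z=\{a\in[0,K]:\ s_k(\tau)(a-k)\geq0\text{ for all }k\in\mathcal K\}.
\]
This interval contains a zero of $F$ and has no point of $\mathcal K$ in its interior, so $F=0$
on $Z$. Thus every limit of the rescaled $\psi$ is, on $y>0$, stationary in the moving frame and
has density in $Z$. The same applies on $y<0$, which proves \eqref{second}.

\medskip\noindent{\bf 3. Proof of (a).}
Choose $t$ uniformly in $[0,T]$. Along some sequence $\delta\downarrow0$, the laws of
$(\gamma_j'(t),\phi^{(t,\gamma_j(t)),\delta})$ converge for all $j$. Each limit law is carried by
$\mathcal G$. It is invariant under $(v,\psi)\mapsto(v,\psi^{(\tau,v\tau),1})$, because
asymptotically this map replaces $t$ by $t+\delta\tau$.

By \eqref{second}, the mean of $d(v,\psi^{0,\lambda})$ under each limit law tends to zero with
$\lambda$. For fixed $\lambda$, this mean is the limit of the means of
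$d(\gamma_j'(t),\phi^{(t,\gamma_j(t)),\lambda\delta})$. A diagonal choice gives scales along which
all $q$ distances tend to zero in $L^1(\mathrm dt)$, and along a subsequence they do so a.e.

\medskip\noindent{\bf 4. Proof of (b).}
Take a point where \eqref{nobad} and the differentiability in Step 1 hold. Move it to the origin
and let $\phi(0,0)=0$. All the fronts in question have the same $v$ and $r$. Suppose that two of
them have different components on the right, and pick $k$ between these components with
$\alpha=|F(k)|>0$. Put
\begin{equation}\label{lk}
l_k(t,x)=f(k)t-kx,
\end{equation}
and let $g=\pm(\phi-l_k)$, with the sign chosen so that $g(t,\gamma(t))=\alpha t+o(t)$. One of the
two fronts shows that $g(0,y)>0$ for arbitrarily small $y>0$. The other gives a sequence
$\delta\downarrow0$ along which
\begin{equation}\label{other}
g(t,x)\leq\alpha t+o(\delta)\qquad\text{for $x\geq\gamma(t)$ and $|t|+|x|=O(\delta)$}.
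\end{equation}

Take $\delta$ in this sequence, and $(t_0,x_0)=(0,y)$ with $0<y<\delta$ and $g(0,y)>0$. We
construct points $(t_n,x_n)$ with $t_n\leq0$ and
\[
d_n=x_n-\gamma(t_n)>0,\qquad g(t_n,x_n)\geq\alpha t_n/4.
\]
Suppose that $|t_n|<\delta$. Comparing with the value of $g$ on $\gamma$, we get
$Kd_n\geq\alpha|t_n|/2$. The box of size $d_n/(4A)$ whose top side is centered at $(t_n,x_n)$
lies to the right of $\gamma$, and its distance to the origin is at most a constant times its
size. By \eqref{nobad} it is not $(\alpha/4)$-bad. Lemma~\ref{conc}(a), applied to $\phi$ and
$l_k$, then gives a point $(t_{n+1},x_{n+1})$ on its base with the required properties.

The numbers $|t_n|$ grow at least geometrically, and $d_n\leq y+2A|t_n|$. So we reach an $n$ with
$\delta\leq|t_n|\leq3\delta$. For small $\delta$ this point violates \eqref{other}. The left side
is treated in the same way.
\end{proof}

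By Lemma~\ref{comp}(a), $\sigma$ is lower semicontinuous on the set of fronts, so $\sigma_\phi$ is
measurable along curves. Two curves have the same derivative at a.e.\ time at which they meet.
Hence $I$ is well defined.

\subsection{Reduction to finitely many curves}\label{S32}

Fix $R<\infty$. A \emph{$\delta$-chain} is a finite sequence of points $(t_0+i\delta,y_i)$ in
$[0,T-\delta]\times[-R,R]$ with $|y_{i+1}-y_i|\leq A\delta$. Errors in the height propagate along
chains, so it is enough to control the bad boxes that a single chain can meet.

\begin{lemma}\label{cover}
For every $\eps>0$ there is a finite union of curves $\Gamma$ with the following property. For
all small $\delta$, every $\delta$-chain has at most $\eps/\delta$ points $z$ for which
$B(z,\delta)$ is $\eps$-bad and avoids $\Gamma$.
\end{lemma}

\begin{proof}
Let $\Gamma_0=\emptyset$, and suppose that $\Gamma_{j-1}$ does not have the property. Then there
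are violating chains with $\delta\downarrow0$. Along a subsequence they converge to a part of
some curve $\gamma_j$. Put $\Gamma_j=\Gamma_{j-1}\cup\gamma_j$.

By \eqref{thin}, choose $\zeta_j$ with
$\Pi_\eps(\Gamma_{j-1}^{2\zeta_j}\setminus\Gamma_{j-1})\leq\eps/2$. Then every neighborhood of
$\gamma_j$ contains a family of non-overlapping $\eps$-bad boxes, of total size at least
$\eps/2$, that avoids $\Gamma_{j-1}^{\zeta_j}$.

If this continues for $n$ steps, take the $j$-th family within distance $\min_{i\leq n}\zeta_i$ of
$\gamma_j$. The $n$ families are then disjoint, so $n\eps/2\leq\Pi_\eps(\R^2)$. The construction
must therefore stop.
\end{proof}

\begin{proposition}\label{skel}
Let $I(\phi)<\infty$ and $\eps>0$, and let $g\geq0$ be measurable along curves with
$\Lambda(g)<\infty$. Write $M_z=M(\eps,\sigma_\phi(z)+1)$. For arbitrarily small $\delta$ there are
a maximal grid $t_i=t_0+i\delta$ in $[0,T]$ and, for each step $[t_i,t_{i+1}]$, a finite set $P_i$
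of points $z=(t_i,x_z)$, such that:\\
(a) $\delta\sum_i\sum_{z\in P_i}g(z)\leq\Lambda(g)+\eps$.\\
(b) The rectangles $[t_i,t_{i+1}]\times\{|y-x_z|\leq(M_z+2A)\delta\}$, $z\in P_i$, are disjoint.
On each of them $|\phi-V_z|\leq\eps\delta$, where $V_z$ is a translate to $(z,\phi(z))$ of a front
of the type found at $z$.\\
(c) Call $(t_i,y)$ \emph{lost} if its box of size $\delta$ is $\eps$-bad and
$|y-x_z|>(M_z+A)\delta$ for all $z\in P_i$. Every $\delta$-chain on the grid has at most
$2\eps/\delta$ lost points.
\end{proposition}

\begin{proof}
Take $\Gamma$ from Lemma~\ref{cover}, and $\delta$ from the sequence that
Proposition~\ref{trace} gives for $\Gamma$. Call a time $t\leq T-\delta$ \emph{good} if (b) holds
on $[t,t+\delta]$ for the points of $\Gamma$ at time $t$. Since $\sigma_\phi<\infty$ a.e.\ on
$\Gamma$, almost every $t$ is eventually good. So the measure $\beta>0$ of the other times in
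$[0,T]$ tends to zero.

Let $P_i$ consist of the points of $\Gamma$ at time $t_i$ if $t_i$ is good, and let
$P_i=\emptyset$ otherwise. Averaging over $t_0\in[0,\delta)$, we find a $t_0$ with
\[
\delta\sum_i\sum_{z\in P_i}g(z)+\beta^{-1/2}\,\delta\,\#\{i:t_i\text{ is not good}\}
\leq\Lambda(g)+\beta^{1/2}.
\]
For small $\delta$ this gives (a), and shows that at most $\eps/\delta$ grid times are not good. If
the box at $(t_i,y)$ meets $\Gamma$, then $y$ is within $2A\delta$ of $\Gamma(t_i)$. So (c)
follows from Lemma~\ref{cover}.
\end{proof}

\subsection{Upper bound}\label{S33}

The following lemma will be used again in Section~\ref{S4}.

\begin{lemma}\label{vitali}
Let $\phi$ be Lipschitz with $\phi(t)\in\cU$ and $\phi(0)=u$. Let $m\geq0$ be a function on
rectangles such that:\\
(i) $\sum_jm(Q_j)\leq m_0<\infty$ for all finite non-overlapping families;\\
(ii) for each $\eps>0$, the ratio of $m$ to size is bounded away from $0$ on $\eps$-bad boxes;\\
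(iii) if $\phi^{(t,x),\delta_n}$ converges to a front $V$ as $\delta_n\downarrow0$, then
\[
\sup_M\liminf_{n\to\infty}\delta_n^{-1}\,
m\big([t,t+\delta_n]\times[x-M\delta_n,x+M\delta_n]\big)\geq\sigma(V).
\]
Then $I(\phi)\leq m_0$.
\end{lemma}

\begin{proof}
By (i) and (ii), $\phi$ is tame. Fix $\Gamma$, $C<\infty$ and $\eps>0$, and put
$g(t)=\sum_{x\in\Gamma(t)}(\sigma_\phi(t,x)\wedge C)$. By Proposition~\ref{trace}, (iii) and
Lebesgue differentiation, for a.e.\ $t$ there are arbitrarily small $\delta$ such that
$[t,t+\delta]\times\R$ contains disjoint rectangles $Q_j$ with
$\sum_jm(Q_j)\geq\int_t^{t+\delta}(g-\eps)$. Vitali's covering theorem and (i) give
$\int_0^T(g-\eps)\leq m_0$. Let $\eps\downarrow0$ and $C\to\infty$, and take the supremum over
$\Gamma$.
\end{proof}

Let $\mathcal L$ be the compact set of paths in $\cU$ that start from $u$ and are $A$-Lipschitz in
$t$. Write $\|\cdot\|_R$ for the supremum norm on $[0,T]\times[-R,R]$. For $\phi\in\mathcal L$ put
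\[
J(\phi)=\sup_{\eps,R}\,\liminf_{N\to\infty}\,-\tfrac1N\log\P(\|\phi_N-\phi\|_R\leq\eps).
\]

\begin{proposition}\label{upper}
$I(\phi)\leq J(\phi)$ for all $\phi\in\mathcal L$.
\end{proposition}

\begin{proof}
Assume that $J(\phi)<\infty$. For $Q=[t,t+\delta]\times[x_1,x_2]$ define
\[
m(Q)=\sup_{\eps>0}\,\liminf_{N\to\infty}\,-\tfrac1N\log
\P\big(|\Phi^Q_{t,t+\delta}\phi(t)-\phi(t+\delta)|\leq\eps
\text{ on }[x_1+A\delta,x_2-A\delta]\big).
\]
For non-overlapping rectangles these events are independent. If $\|\phi_N-\phi\|_R\leq\eps/3$ with
$R$ large, then by Lemma~\ref{comp}(a) they all occur, up to a negligible event. This gives (i)
with $m_0=J(\phi)$. Condition (ii) follows from Lemma~\ref{conc}(b).

For (iii), suppose that $|\phi^{z,\delta}-V|\leq\eps/4$ on $[0,1]\times[-M-A,M+A]$, and let $Q$ be
the corresponding rectangle at $z$. Up to a negligible event, the event defining $m(Q)$ with
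tolerance $\eps\delta/4$ implies a translate of $E_{\delta N}(V,\eps,M)$. So (iii) follows from
Theorem~\ref{T1}(a), and Lemma~\ref{vitali} applies.
\end{proof}

\subsection{Lower bound}\label{S34}

\begin{proposition}\label{lower}
If $I(\phi)<\infty$, then
$\liminf_N\frac1N\log\P(\|\phi_N-\phi\|_R\leq\eps)\geq-I(\phi)$ for all $\eps$ and $R$.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{skel} with $g=\sigma_\phi$. For $z\in P_i$, apply Theorem~\ref{T1}(a) and
Lemma~\ref{strip} to $V_z$ at scale $\delta N$. This gives an event $G_z$, determined by the arrows
in $N([t_i,t_{i+1}]\times\{|y-x_z|\leq M_z\delta\})$, with
$\P(G_z)\geq\exp[-\delta N\sigma_\phi(z)-o(N)]$. These finitely many events are independent, so
their intersection $G$ satisfies
\[
\P(G)\geq\exp[-N(I(\phi)+\eps)-o(N)].
\]

We claim that, with probability tending to $1$ given $G$, for all $i$ and $|y|\leq R$,
\begin{equation}\label{rec}
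|\phi_N-\phi|(t_{i+1},y)\leq\max_{|y'-y|\leq A\delta}|\phi_N-\phi|(t_i,y')
+10\eps\delta+2A\delta\,1_{\{(t_i,y)\text{ is lost}\}}.
\end{equation}
Suppose first that $|y-x_z|\leq(M_z+A)\delta$ for some $z\in P_i$. Then the box at $(t_i,y)$ lies in
the rectangle of $z$, and only $G_z$ affects its arrows. Compare $\phi_N$ with the system started
from $V_z(t_i)$, using Lemmas~\ref{comp}(a) and \ref{strip} and Proposition~\ref{skel}(b). For all
other $y$ the arrows in the box are independent of $G$. Compare $\phi_N$ with the system started
from $\phi(t_i)$, and use Lemma~\ref{conc}(b). This proves \eqref{rec}.

Iterating \eqref{rec} backwards from a point with $|y|\leq R-AT$ produces a $\delta$-chain. By
Proposition~\ref{skel}(c), and Lemma~\ref{comp}(b) for the times off the grid,
\[
\|\phi_N-\phi\|_{R-AT}\leq10\eps T+4A\eps+5A\delta
\]
with conditional probability tending to $1$. Since $\eps$ and $\delta$ can be taken arbitrarily
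small and $R$ arbitrarily large, the claim follows.
\end{proof}

We can now complete the proof of Theorem~\ref{T2}. By Lemma~\ref{comp}(b) and the
Arzel\`a--Ascoli theorem, the event that $\phi_N$ lies outside a given neighborhood of
$\mathcal L$ is negligible. Propositions~\ref{upper} and \ref{lower} give matching local bounds on
$\mathcal L$, and show that $I=J$ there. As $J$ is lower semicontinuous and $\mathcal L$ is
compact, (a) follows. Part (b) follows from the first paragraph of Section~\ref{S31} and from
Lemma~\ref{conc}(b).

For (c), suppose that the total variation of $\rho$ inside a box of size $\delta$ is a small
multiple of $\delta$. By the Poincar\'e inequality, the rescaled density is then close in $L^1$ to a
constant $k$. So the rescaled $\phi$ is uniformly close to $l_k$ of \eqref{lk}, and the box is not
$\eps$-bad. Hence $\phi$ is tame. Up to a set of length zero, every point is either a point of
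approximate continuity of $\rho$, where the cost is zero, or a jump point, where the blow-up is the
corresponding $V_{a,b}$. By rectifiability and the Rankine--Hugoniot relation, countably many curves
cover the jump set up to a set of length zero. This proves (c).

\section{Proof of Theorem~\ref{T3}}\label{S4}

In Section~\ref{S41} we compute $\sigma$ by alternating time reversal with Theorem~\ref{T1}(c). In
Section~\ref{S42} we pass from jumps to general weak solutions.

\subsection{Time reversal}\label{S41}

A star refers to the system with kernel $p^*(z)=p(-z)$, whose flux is $-f$.

\begin{lemma}\label{rev}
$\sigma(a,b)=\sigma^*(a,b)+\int_b^aF(k)\s''(k)\d k$ for all $a\neq b$.
\end{lemma}

\begin{proof}
Take an initial density that equals $a$ on $[-3A,0)$ and $b$ on $(0,3A]$, and decays linearly to
$0$ on both sides. If the slopes are small, then the characteristics on each side do not cross
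before time $1$. We thus obtain a weak solution $\psi$ on $[0,1]$ whose density has compact support,
has one jump $(a,b)$, and is Lipschitz elsewhere. By Theorem~\ref{T2}(c), its rate is $\sigma(a,b)$,
and the rate of $\psi(1-\cdot)$ for the starred system is $\sigma^*(a,b)$.

Put $\mathcal S_t=\int\s(-\partial_x\psi(t,x))\d x$. Only the jump produces entropy, so
\[
\mathcal S_1-\mathcal S_0=\int_a^bF'\s'\d k=\int_b^aF\s''\d k.
\]
There are no boundary terms, because $\s'$ has only logarithmic singularities at $0$ and $K$.

Normalize all heights to vanish at $+\infty$, and give a finite configuration the weight
$\pi(\eta)=\prod_i\omega(\eta(i))$. By the second line of \eqref{prod}, $\pi$ times the rate of a
transition equals $\pi$ times the starred rate of the opposite transition. By the first line, the two
systems have the same total jump rates. Hence time reversal maps $\sum_\eta\pi(\eta)\P_\eta$ to
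$\sum_\eta\pi(\eta)\P^*_\eta$.

Assume that $\sigma(a,b)<\infty$. Let $O$ be the event that $|\phi_N-\psi|\leq\eps$ everywhere and
that all particles stay in $[-RN,RN]$. By Mogulskii's theorem \cite[Theorem 5.1.2]{DeZe}, there are
sets of configurations, with weight $\exp[-N\mathcal S_0+o(N)]$ and with support in a fixed
macroscopic interval, whose rescaled heights tend uniformly to $\psi(0)$. The outermost particles move
at bounded rates. So for large $R$ they leave $[-RN,RN]$ with probability at most
$\exp[-N(\sigma(a,b)+1)]$. Theorem~\ref{T2} holds for every sequence of initial conditions, and so
\[
\sum_\eta\pi(\eta)\P_\eta(O)\geq\exp[-N(\mathcal S_0+\sigma(a,b))-o(N)].
\]

After time reversal, bound the same sum from above by Mogulskii's theorem, Lemma~\ref{comp}(a) and
the upper bound for the starred system. Letting $\eps\downarrow0$, we get
$\mathcal S_0+\sigma(a,b)\geq\mathcal S_1+\sigma^*(a,b)$. This is trivial if $\sigma(a,b)=\infty$, and
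the opposite inequality follows by symmetry.
\end{proof}

Let $a'$ be a zero of $F$ strictly between $a$ and $b$. Then
\begin{equation}\label{sub}
\sigma(a',b)\leq\sigma(a,b)\leq\sigma(a,a')+\sigma(a',b).
\end{equation}
The first inequality is Theorem~\ref{T1}(c). For the second, note that $V_{a,b}$ is a uniform limit of
weak solutions with two parallel jumps $(a,a')$ and $(a',b)$. Apply Theorem~\ref{T2} to these, and then
Lemma~\ref{comp}(a).

We now prove Theorem~\ref{T3}(a). Let $\Sigma(a,b)$ be the right-hand side of \eqref{formula}. Since
$\Sigma-\Sigma^*=\int_b^aF\s''\d k$, Lemma~\ref{rev} shows that $\sigma(a,b)=\Sigma(a,b)$ if and only
if $\sigma^*(a,b)=\Sigma^*(a,b)$. We prove both identities by induction on the number of zeros of $F$
between $a$ and $b$, which is finite by analyticity.

Let $a'$ be the first zero after $a$ in the direction of $b$. As $F$ has one sign between $a$ and $a'$,
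the jump $(a,a')$ satisfies Oleinik's condition for $f$ or for $-f$. By the equivalence above we may
assume that it does so for $f$. Then $\sigma(a,a')=\Sigma(a,a')=0$. If $a'=b$, we are done. Otherwise
\eqref{sub} and the induction hypothesis give
\[
\sigma(a,b)=\sigma(a',b)=\Sigma(a',b)=\Sigma(a,b).
\]

\subsection{General weak solutions}\label{S42}

Let $\phi$ be a weak solution with $\phi(0)=u$, and write $H(\phi)=H(\phi,(0,T)\times\R)$.
Theorem~\ref{T3}(b) consists of the next two lemmas.

\begin{lemma}
$I(\phi)\leq H(\phi)$.
\end{lemma}

\begin{proof}
We use the compactness theorem of Murat and Tartar \cite{Ta}: if the flux is smooth and not affine on
any interval, then bounded solutions of \eqref{cl} whose entropy productions are locally bounded as
measures are precompact in $L^1_{\rm loc}$. It applies to any sequence along which $H(\cdot,O)$ is
bounded. Indeed, the production of a smooth convex entropy $g$ is $\int g''(k)\mu_k\d k$. Its positive
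part has bounded mass because $\inf\s''>0$, and testing against a cut-off function then bounds its
negative part locally. Also, by Fatou's lemma, $H(\cdot,O)$ is lower semicontinuous under
$L^1_{\rm loc}$-convergence of densities.

Assume that $H(\phi)<\infty$, and apply Lemma~\ref{vitali} with $m(Q)=H(\phi,\operatorname{int}Q)$.
Condition (i) is clear. If (ii) failed, then rescaled $\eps$-bad boxes would converge to a solution that
is entropic in the open unit box and $(\eps/2)$-bad. This contradicts Kruzhkov's local uniqueness
theorem, applied from suitable initial times tending to $0$.

For (iii), a front is either affine, with cost zero, or a jump $V_{a,b}$. For the latter, $\mu_k^+$ has
mass
\begin{equation}\label{mk}
m_k=[\sgn(a-b)F(k)]^+\,1_{\{a\wedge b<k<a\vee b\}}
\end{equation}
per unit of time. So (iii) follows from compactness, lower semicontinuity and \eqref{formula}.
\end{proof}

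\begin{lemma}
$H(\phi)\leq I(\phi)$.
\end{lemma}

\begin{proof}
Assume that $I(\phi)<\infty$. Define $m_k(z)$ along curves by \eqref{mk}, with $m_k(z)=0$ where the front
is affine, and put $\nu_k(O)=\Lambda(m_k1_O)$. Choose increasing sets $\Gamma_n$ that realize the supremum
$\Lambda(\sigma_\phi)$. On any curve, $\sigma_\phi$ vanishes a.e.\ outside $\bigcup_n\Gamma_n$, and hence so
do all the $m_k$. Thus each $\nu_k$ is a measure carried by $\bigcup_n\Gamma_n$, and
\[
\int_0^K\s''(k)\,\nu_k(\R^2)\d k=I(\phi).
\]
It suffices to show that $\mu_k\leq\nu_k$ whenever $\nu_k$ is finite.

\medskip\noindent{\bf 1. Reduction to triangles.}
Let $g=\phi-l_k$. Let $\Delta\subset(0,T)\times\R$ be a closed triangle with a base at constant time and two
later sides of speeds $\pm2A$. We will show that the variations of $g$ satisfy
\begin{equation}\label{TV}
\operatorname{Var}_{\rm sides}g-\operatorname{Var}_{\rm base}g\leq2\nu_k(\Delta).
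\end{equation}
Since $\nabla g=(f(\rho)-f(k),k-\rho)$, for a.e.\ translate of $\Delta$ the left-hand side is the outward
flux through $\partial\Delta$ of the field whose divergence is $2\mu_k$. So \eqref{TV} gives
$\mu_k*1_{-\Delta}\leq\nu_k*1_{-\Delta}$. Dividing by the area and shrinking $\Delta$, we get
$\mu_k\leq\nu_k$.

\medskip\noindent{\bf 2. One step backwards.}
Apply Proposition~\ref{skel} to the function $m_k1_{\Delta'}$, where $\Delta'$ is a neighborhood of $\Delta$
and $R$ is large. We claim that, if $(t_i,y)$ is not lost, then for both signs
\begin{equation}\label{back}
\pm g(t_{i+1},y)\leq\max_{|y'-y|\leq A\delta}\pm g(t_i,y')+2\eps\delta
+\delta\sum_{z\in P_i}m_k(z)1_{\{|y-x_z|\leq2A\delta\}}.
\end{equation}
If the box is not $\eps$-bad, then this follows from Lemma~\ref{conc}(a). Otherwise we replace $\phi$ by
some $V_z$, at the price $2\eps\delta$. If $V_z$ is affine on the box, as it is when $|y-x_z|>2A\delta$,
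then there is no further error.

So let $V_z$ have a jump $(a,b)$, and take the plus sign, the other being symmetric. If $F(k)\geq0$ or
$a<k<b$, go backwards at the speed of the jump. This lowers $V_z-l_k$ by
$-F(k)\delta\leq m_k(z)\delta$. In the remaining cases the level line of $V_z-l_k$ can be followed back to
time $t_i$, and its speed is at most $A$. This proves \eqref{back}. At a lost point the error is at most
$2A\delta$.

\medskip\noindent{\bf 3. Tracing the extrema.}
Up to an arbitrarily small error, $\operatorname{Var}_{\rm sides}g$ equals $\sum_{j=0}^qc_jg(z_j)$. Here the
$z_j$ run along the sides from one corner of the base to the other, the signs of the $c_j$ alternate,
$|c_0|=|c_q|=1$, and $|c_j|=2$ otherwise. Fix these points before choosing $\eps$ and $\delta$.

From each inner $z_j$, moved to the nearest grid time, run a chain backwards to the grid time nearest the
base. At each step choose the maximizer in \eqref{back}, with the sign of $c_j$. Since the sides have speed
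$2A$, chains enter in the order of the $z_j$. Whenever two neighboring chains are within $4A\delta$, delete
both. This changes the weighted sum by $O(\delta)$, and the signs still alternate.

The surviving chains do not cross, and each $z\in P_i$ contributes to \eqref{back} for at most one chain. At
the base, the alternating sum is at most $\operatorname{Var}_{\rm base}g+O(q\delta)$. By
Proposition~\ref{skel}(a) and (c),
\[
\sum_jc_jg(z_j)\leq\operatorname{Var}_{\rm base}g+2\nu_k(\Delta')+Cq(\eps+\delta).
\]
Let $\delta,\eps\downarrow0$ and $\Delta'\downarrow\Delta$ to obtain \eqref{TV}.
\end{proof}

\section{Proof of Theorem~\ref{T4}}\label{S5}

In Section~\ref{S51} we show that the flux has two humps. In Section~\ref{S52} we show that one blocked bond
holds back both humps, whereas an entropy formula would charge for each of them.

\subsection{Two humps}\label{S51}

Let $h'$ be the height of the system with $\beta=0$, driven by the same arrows. If $h\geq h'$ and
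$h(i)=h'(i)$, then $\eta(i)\geq\eta'(i)$ and $\eta(i+1)\leq\eta'(i+1)$. So by \eqref{attr} the order
$h\geq h'$ is preserved. With $\beta=0$, configurations in $\{0,1\}^\Z$ or in $\{1,2\}^\Z$ evolve as TASEP.
Therefore
\begin{equation}\label{humps}
f(\rho)\geq\rho(1-\rho),\qquad f(1+\rho)\geq\rho(1-\rho),\qquad0\leq\rho\leq1.
\end{equation}

Next start from $\eta\equiv1$, and put $g_t=h_t-h_0$ and $y(t)=\E[\beta^{-g_t(0)}]$. A jump over the bond
$(0,1)$ either has rate $\beta$, or has rate $1$ and makes $g(0)$ equal to $g(-1)$ or $g(1)$. By translation
invariance, $y'\leq3y$. Jensen's inequality then gives
\begin{equation}\label{valley}
f(1)\leq3/\log(1/\beta).
\end{equation}

Fix $0<r<\frac14$, and let $b_0<\frac12$ solve $b_0(1-b_0)=r$. By \eqref{valley} we can take $\beta$ so small
that $f(1)<r$. Since $f(0)=f(2)=0$, \eqref{humps} shows that $\{f>r\}$ has components $(b_1,a_1)$ and
$(b_2,a_2)$ with
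\[
(b_0,1-b_0)\subset(b_1,a_1)\subset(0,1),\qquad(1+b_0,2-b_0)\subset(b_2,a_2)\subset(1,2).
\]

\subsection{Comparison of the costs}\label{S52}

The jumps $(a_1,b_1)$ and $(a_2,b_2)$ have speed $0$ and current $r$. Let $A_0$ be the constant of
Lemma~\ref{comp} for TASEP. On $[-A_0,A_0]$, their initial heights are within $A_0b_0$ of those of the steps
$(1,0)$ and $(2,1)$, respectively. Use $h\geq h'$ and Lemma~\ref{comp}(a). Up to a negligible event,
$E_N(V_{a_j,b_j},\eps,1)$ then implies that TASEP, started from a step, carries fewer than
$n=\lceil(r+A_0b_0+3\eps)N\rceil$ particles across the origin by time $N$.

By the last-passage representation of TASEP \cite{Se98}, the time of the $n$-th crossing is a maximum of at
most $4^n$ sums of $2n-1$ independent standard exponentials. By Chernoff's bound, it exceeds $N$ with
probability at most $400^n\e^{-9N/10}$. Hence, for $r$ small enough independently of $\beta$,
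\[
\sigma(a_1,b_1)\geq\tfrac34,\qquad\sigma(a_2,b_2)\geq\tfrac34.
\]

On the other hand, the step $(2,0)$ does not move as long as no arrow appears on its central bond. Hence
$\sigma(2,0)\leq1$. For this jump $F=f\geq0$. If $m$ existed, then
\[
1\geq\sigma(2,0)=\int f\d m\geq\sum_{j=1}^2\int_{(b_j,a_j)}(f-r)\d m
=\sigma(a_1,b_1)+\sigma(a_2,b_2)\geq\tfrac32,
\]
which is a contradiction. \qed

\begin{thebibliography}{99}\small
\bibitem{AdHR} L.~Avena, F.~den Hollander and F.~Redig, Large deviation principle for one-dimensional random
walk in dynamic random environment: attractive spin-flips and simple symmetric exclusion, \emph{Markov
Process.\ Related Fields} 16 (2010).
\bibitem{BGRS} C.~Bahadoran, H.~Guiol, K.~Ravishankar and E.~Saada, Euler hydrodynamics of one-dimensional
attractive particle systems, \emph{Ann.\ Probab.} 34 (2006).
\bibitem{BF} J.~Barr\'e and O.~Feliachi, How general is the Jensen--Varadhan large deviation functional for 1D
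conservation laws?, arXiv:2401.08371.
\bibitem{BBMN} G.~Bellettini, L.~Bertini, M.~Mariani and M.~Novaga, $\Gamma$-entropy cost for scalar
conservation laws, \emph{Arch.\ Ration.\ Mech.\ Anal.} 195 (2010).
\bibitem{BM} M.~Bramson and T.~Mountford, Stationary blocking measures for one-dimensional nonzero mean
exclusion processes, \emph{Ann.\ Probab.} 30 (2002).
\bibitem{Co} C.~Cocozza-Thivent, Processus des misanthropes, \emph{Z.\ Wahrsch.\ Verw.\ Gebiete} 70 (1985).
\bibitem{DDV} S.~Das, D.~Dauvergne and B.~Vir\'ag, Upper tail large deviations of the directed landscape,
preprint, 2024.
\bibitem{DZ} S.~Das and W.~Zhu, Upper-tail large deviation principle for the ASEP, \emph{Electron.\ J.\
Probab.} 27 (2022).
\bibitem{DOW} C.~De Lellis, F.~Otto and M.~Westdickenberg, Structure of entropy solutions for
multi-dimensional scalar conservation laws, \emph{Arch.\ Ration.\ Mech.\ Anal.} 170 (2003).
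\bibitem{DeZe} A.~Dembo and O.~Zeitouni, \emph{Large Deviations Techniques and Applications}, 2nd ed.,
Springer, 1998.
\bibitem{Je} L.~Jensen, \emph{Large deviations of the asymmetric simple exclusion process in one dimension},
PhD thesis, New York University, 2000.
\bibitem{LO} X.~Lamy and F.~Otto, On the regularity of weak solutions to Burgers' equation with finite entropy
production, arXiv:1704.07633.
\bibitem{Li} T.M.~Liggett, \emph{Interacting Particle Systems}, Springer, 1985.
\bibitem{Mar} E.~Marconi, The rectifiability of the entropy defect measure for Burgers equation,
arXiv:2004.09932.
\bibitem{Ma} M.~Mariani, Large deviations principles for stochastic scalar conservation laws, \emph{Probab.\
Theory Related Fields} 147 (2010).
\bibitem{Pa} E.Yu.~Panov, Existence of strong traces for quasi-solutions of multidimensional conservation laws,
\emph{J.\ Hyperbolic Differ.\ Equ.} 4 (2007).
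\bibitem{Pr} D.~Preiss, Geometry of measures in $\R^n$: distribution, rectifiability, and densities,
\emph{Ann.\ of Math.} 125 (1987).
\bibitem{QT} J.~Quastel and L.-C.~Tsai, Hydrodynamic large deviations of TASEP, arXiv:2104.04444.
\bibitem{Se98} T.~Sepp\"al\"ainen, Coupling the totally asymmetric simple exclusion process with a moving
interface, \emph{Markov Process.\ Related Fields} 4 (1998).
\bibitem{Se99} T.~Sepp\"al\"ainen, Existence of hydrodynamics for the totally asymmetric simple $K$-exclusion
process, \emph{Ann.\ Probab.} 27 (1999).
\bibitem{Ta} L.~Tartar, Compensated compactness and applications to partial differential equations, in
\emph{Nonlinear Analysis and Mechanics: Heriot-Watt Symposium IV}, Pitman, 1979.
\bibitem{Va} S.R.S.~Varadhan, Large deviations for the asymmetric simple exclusion process, \emph{Adv.\ Stud.\
Pure Math.} 39 (2004).
\bibitem{Vi} Y.~Vilensky, \emph{Large deviation bounds for the totally asymmetric simple exclusion process}, PhD
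thesis, New York University, 2008.
\end{thebibliography}

\end{document}
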